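\documentclass[12pt,a4paper,reqno]{amsart}

\usepackage{amsthm,amssymb,a4}
\usepackage[T1]{fontenc}
\usepackage[british]{babel}
\usepackage{hyperref}
\usepackage{mathtools}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sgn}{sgn}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\hh}{\mathbf{h}}
\allowdisplaybreaks[4]

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{facts}[lemma]{Facts}
\newtheorem{example}[lemma]{Example}
\newtheorem{corollary}[lemma]{Corollary}

\begin{document}

\title[Quartic Kontsevich model and zero sets in Fock space]{The triviality
problem of the quartic Kontsevich model \\ for arbitrary spectrum, \\ and zero
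sets in Fock space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a quadrature domain in the plane determines all moments of the
lowest mode of the quartic Kontsevich model, for any real external matrix $E$
and with an error independent of the size of the matrices. As a consequence,
this mode has a non-Gaussian continuum limit at coupling $\lambda$ if and only
if a non-zero function in the Bargmann--Fock space vanishes on the spectrum of
$E/\sqrt{\lambda}$. The proof uses no genus expansion. It rests on an exact
representation by random integer partitions.
\end{abstract}

\subjclass[2020]{81T08, 81T75, 60B20, 30H20, 05E05}
\keywords{Matrix models; Quadrature domains; Fock space; Integer partitions;
Triviality}

\maketitle

\section{Introduction}

The differentials whose symmetry was established by Hock, Shadrin and
Wulkenhaar in \cite{HSW} originate from the \emph{quartic Kontsevich model}.
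This is the probability measure proportional to
\begin{align}
\exp\Big(-\Tr\Big(E\Phi^2+\frac{\lambda}{4}\Phi^4\Big)\Big)\,d\Phi
\label{model}
\end{align}
on Hermitian $N\times N$ matrices. Here $N\geq 2$, $\lambda>0$ and
$E=\diag(E_1,...,E_N)$ with $E_1\leq ...\leq E_N$ of either sign; the customary
prefactor $N$ of the trace is absorbed by a rescaling. The planar sector is
described by a rational function $x$ and its reflection $y(v)=-x(-v)$
\cite{GHW19,SW,BHW}. The involution $v\mapsto -v$ governs genus $0$ \cite{HW},
and a conjectural solution in all genera was proposed in \cite{HLW}.

These results concern the coefficients of a formal expansion. The question
behind them concerns the measure itself. Let $(E_j)$ be the spectrum of a
Laplacian on a noncommutative space, fix $\lambda$, and send $N\to\infty$ while
adjusting the mass and the normalisation of $\Phi$. Does the interaction
survive? For four-dimensional Moyal space the model is renormalisable to all
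orders \cite{GW}, its $\beta$-function vanishes \cite{DGMR}, and its planar
sector is solved \cite{GHW20}. For two-dimensional Moyal space the measure was
constructed in \cite{Wang,SWW}; the four-dimensional case is posed as a
conjecture in \cite{SWW}. For the ordinary $\phi^4_4$-model the answer is
negative \cite{ADC}.

We decide the question, for the lowest mode $\Phi_{11}$, for every spectrum.
Put $a_j=E_j/\sqrt{\lambda}$ and let $u:\mathbb{C}\to[0,\infty]$ be the least
solution of
\begin{align}
\partial\bar\partial u\leq 1_{\{\Re z<0\}}-\pi\sum_{j=1}^N\delta_{a_j}\;,
\qquad \partial\bar\partial=\tfrac14\Delta\;.
\label{obstacle}
\end{align}
We set
\[
D=\{u>0\}\cup\{\Re z>0\}\;,\qquad m=\dist(a_1,\partial D)\;.
\]
Informally, the right half-plane is filled with a fluid, an area $\pi$ is
injected at every $a_j$, and $D$ is the resulting region. Whenever the planar
solution exists with positive parameters, $D$ is the image under $x$ of the
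right half-plane, and the involution gives its Schwarz function
(Lemma~\ref{lem:planar}). We will show that this planar object controls the full
matrix integral. With $dA$ the area measure and $B(z,r)$ the open disc, let
\[
I_k=\lim_{r\to\infty}\Big(\frac k2\log r-\frac{1}{2\pi}\int_{D\cap B(0,r)}
\log\Big(1+\frac{k}{1+|z-a_1|^2}\Big)dA\Big)\;.
\]

\begin{theorem}
\label{thm:moments}
There is $\delta>0$, and for every $\Gamma$ a constant $C$, such that for all
$N,E,\lambda$ with $a_2-a_1\leq\Gamma$ and all real $k\geq 1$ one has
\[
\big|\log\E\,|\lambda^{1/4}\Phi_{11}|^k-I_k\big|\leq C\,k^{1-\delta}\;.
\]
\end{theorem}

The distance $m$ plays the r\^ole of a renormalised mass.

\begin{theorem}
\label{thm:dichotomy}
Let $a_2-a_1\leq\Gamma$ and $\phi=\Phi/(\E\,\Phi_{11}^2)^{1/2}$.
\begin{itemize}
\item[(a)] Along any sequence of data $(N,E,\lambda)$ with $m\to\infty$, the
law of $\phi_{11}$ converges to the standard Gaussian law.
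\item[(b)] If $m\leq m_0$ and $\mathsf{R}=\diag\big((1+a_j-a_1)^{-1}\big)$, then
for $k\geq1$ and integers $l\geq2$
\[
\E\,|\phi_{11}|^k\leq (Ck)^{k/4}\;,\qquad
\E\Tr(\mathsf{R}\phi)^{2l}\leq C_l\;,\qquad
\E\log|\phi_{jj}|\geq -C'\;.
\]
The constants depend only on $\Gamma$ and $m_0$, and $C'$ in addition on an upper
bound for $a_j-a_1$.
\end{itemize}
\end{theorem}

Now fix $\lambda$ and an infinite sequence $E_1\leq E_2\leq ...\to\infty$. A
\emph{continuum limit} is a limit of the finite-dimensional distributions of
$Z_N^{-1/2}\Phi$ along a subsequence $N\to\infty$, where $\Phi$ has the law
\eqref{model} for $E_1+\mu_N,...,E_N+\mu_N$. The numbers $\mu_N\in\mathbb{R}$ and
$Z_N>0$ are arbitrary. The \emph{Fock space} consists of the entire functions $G$
with $\int|G|^2e^{-|z|^2}dA<\infty$. We count constants as Gaussian.

\begin{theorem}
\label{thm:criterion}
The following are equivalent.
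\begin{itemize}
\item[(i)] In some continuum limit $\phi$, the entry $\phi_{11}$ is not Gaussian.
\item[(ii)] There is a continuum limit with finite moments of all orders, in
which every $\phi_{jj}$ is almost surely non-zero and $\phi_{11}$ is not
Gaussian.
\item[(iii)] A non-zero function in Fock space vanishes at all points
$E_j/\sqrt{\lambda}$, with multiplicity.
\end{itemize}
\end{theorem}

\begin{corollary}
\label{cor:weyl}
Assume that $2t^{-2}\,\#\{j:E_j\leq t\}\to\beta\in[0,\infty]$. Then the
conditions of Theorem~\ref{thm:criterion} hold if $\pi\beta\lambda<1$ and fail if
$\pi\beta\lambda>1$. If $\sin\pi\alpha=\pi\beta\lambda$ with
$0\leq\alpha\leq\frac12$, then in every continuum limit with non-Gaussian
$\phi_{11}$
\[
\frac{\alpha}{4}-o(1)\leq\frac{\log\E\,|\phi_{11}|^k}{k\log k}
\leq\frac{1-\alpha}{4}+o(1)\qquad(k\to\infty)\;.
\]
\end{corollary}

Thus the interaction of the lowest mode survives for all $\lambda$ in spectral
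dimension below four, and for no $\lambda$ above four. Four-dimensional Moyal
space has the eigenvalues $n\geq0$ with multiplicity $n+1$, for any finite
deformation parameter after rescaling. There $\beta=1$, the threshold is
$\lambda=1/\pi$, and $\alpha$ is the exponent found in the planar sector in
\cite{GHW20}. The limits are subsequential, and the Gaussian statement is proved
for $\Phi_{11}$ only; see sec.~\ref{sec:outlook}.

In sec.~\ref{sec:partitions} we obtain \eqref{model} as a corner of an integral
over a Grassmannian and expand the latter in characters, by the method of
\cite{DFI,KSW}. The result is a Pfaffian measure on integer partitions. (A
different Pfaffian formula for \eqref{model} is given in \cite{BW}.) In
secs.~\ref{sec:kernel} and \ref{sec:local} we prove that these partitions follow
$D$ on all scales. Combining an obstacle problem with H\"ormander's estimate is a
known technique for Bergman kernels, see \cite{AHM}. Our projection is not
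orthogonal, and the identity \eqref{lyapunov} substitutes for orthogonality. The
theorems are deduced in secs.~\ref{sec:lowest}--\ref{sec:zeros}. We detect
non-Gaussian laws by their tails, as in \cite{HS}.

\section{Preliminaries}

Rescaling $\Phi$ replaces $(E_j,\lambda)$ by $(a_j,1)$, so we take $\lambda=1$.
We call the $a_j$ \emph{modes}. The positive constants $c,C$ may change from line
to line and may depend on $\Gamma$. We write $\langle z\rangle=(1+|z|^2)^{1/2}$,
and $|S|$ for the area of a plane set $S$.

\begin{facts}
\label{facts}
\begin{enumerate}
\item Partial balayage \cite{Sakai,GS}. Given finitely many modes, call
$U\geq0$ a \emph{supersolution} if $|z|^2-U-\sum_j\log|z-a_j|^2$ is subharmonic.
There is a least supersolution $U$. It is continuous with values in $[0,\infty]$,
the set $D=\{U>0\}$ is bounded, and
$\partial\bar\partial U=1_D-\pi\sum_j\delta_{a_j}$. The maximum principle and
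Harnack's inequality give
\begin{align}
\sup_{B(\zeta,r)}U&\geq r^2 &&\text{if $\zeta\in\overline{D}$ and $B(\zeta,r)$
contains no mode},
\label{nondeg}\\
\sup_{B(\zeta,r)}U&\leq C\Big(\inf_{B(\zeta,r)}U+r^2\Big)
&&\text{if $B(\zeta,2r)$ contains no mode}.
\label{harnack}
\end{align}

\item Fock space \cite{Zhu}. The $e_h=z^h/\sqrt{h!}$ form an orthonormal basis,
with coordinates $\delta_h(f)=f^{(h)}(0)/\sqrt{h!}$. The vectors
$k_\zeta=e^{\bar\zeta z-|\zeta|^2/2}$ satisfy
$\frac1\pi\int k_\zeta\langle k_\zeta,\cdot\rangle\,dA=\mathrm{id}$. With
$|f|_*(z)=|f(z)|e^{-|z|^2/2}$ one has
\[
\|f\|_\sigma^2:=\sum_h(h+1)^\sigma|\delta_h(f)|^2\asymp
\int|f|_*^2\langle z\rangle^{2\sigma}dA\;,\qquad
|f|_*(z)\leq C\langle z\rangle^{-\sigma}\|f\|_\sigma\;.
\]

\item Bargmann transform. The map $f\mapsto\psi_f$ which sends $e^{az}$ to
$e^{a^2/2-(s-a)^2}$ is a multiple of a unitary map onto $L^2(\mathbb{R},ds)$. One
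has
\begin{align}
|f|_*(t+\mathrm{i}t')=\sqrt{2/\pi}\,\Big|\int\psi_f(s)\,
e^{-(s-t)^2+2\mathrm{i}t's}ds\Big|
\label{bargmann}
\end{align}
and $\|f\|_2\asymp\|s^2\psi_f\|_{L^2}+\|\psi_f''\|_{L^2}$.

\item H\"ormander's estimate \cite[\S4.4]{Hor}. Let $\varphi$ be subharmonic on
$\mathbb{C}$, and smooth with $\partial\bar\partial\varphi\geq\frac12$ near the
support of a test function $g$. Then $\bar\partial v=g$ has a solution with
$\int|v|^2e^{-\varphi}dA\leq C\int|g|^2e^{-\varphi}dA$.
\end{enumerate}
\end{facts}

\begin{lemma}
\label{lem:geometry}
Let $U,D$ be as in Facts~\ref{facts}.(1), let $a_1$ be the smallest mode and
$m=\dist(a_1,\partial D)$.
\begin{itemize}
\item[(a)] If $|z-a_j|\leq|z'-a_j|$ for all $j$, then $U(z)\geq U(z')$.
\item[(b)] $D\subset\{\Re z>a_1-m\}$, and $U\geq m^2/16$ on $B(a_1,m/4)$.
\item[(c)] Let $S_t=\{z:\dist(z,D)\leq t,\ U(z)\leq t^2\}$. There are absolute
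constants $C,\delta_0>0$ with $|S_t\cap B(y,R)|\leq CR^2(t/R)^{\delta_0}$ for all
real $y$ and $R,t>0$.
\end{itemize}
\begin{proof}
(a) All modes lie in the closed half-plane which contains $z$ and is bounded by
the bisector of $z$ and $z'$. Let $U^*$ be the reflection of $U$ in the bisector.
Keep $U$ on this half-plane and replace it by $\min(U,U^*)$ on the other one. The
new function is at most $U$, with equality on the bisector, so it inherits the
mean value inequality there. It is therefore a supersolution and equals $U$.

(b) Take $z\notin D$ with $|z-a_1|=m$. Every $z'$ with $\Re z'\leq a_1-m$
satisfies the hypothesis of (a), so $U(z')=0$. Next, \eqref{nondeg} provides $z'$
in the closure of $B(a_1-m/2,m/4)$ with $U(z')\geq m^2/16$, and (a) applies to
this $z'$ and any $z\in B(a_1,m/4)$.

(c) Consider an open square of side $s\geq Ct$ and centre $\zeta$ which does not
meet $\mathbb{R}$. If $B(\zeta,s/8)$ misses $\overline{D}$, then $B(\zeta,s/16)$
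misses $S_t$. Otherwise \eqref{nondeg} gives a point within $s/4$ of $\zeta$
where $U\geq s^2/64$, and by \eqref{harnack} we have $U\geq cs^2>t^2$ on a disc of
radius $cs$ around it. So for a fixed large $q$, one of the $q^2$ subsquares of
side $s/q$ misses $S_t$. We start with four squares of side $R$ and iterate down
to side $Ct$. Each step reduces the area by the factor $1-q^{-2}$.
\end{proof}
\end{lemma}

The half-plane in \eqref{obstacle} can be produced by further modes. We add to
$a_1,...,a_N$ the mode $\sqrt M$ with multiplicity $M$, where $M$ is large and
$N+M$ is even. Let $U_M,D_M,m_M$ be the data of Lemma~\ref{lem:geometry} for this
family.

\begin{lemma}
\label{lem:halfplane}
The least solution $u$ of \eqref{obstacle} exists. As $M\to\infty$ one has
$D_M\uparrow D$, $m_M\uparrow m$ and
\[
\frac k2\log\sqrt M-\frac1{2\pi}\int_{D_M}
\log\Big(1+\frac k{1+|z-a_1|^2}\Big)dA\longrightarrow I_k\;.
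\]
\begin{proof}
The added modes alone give the disc $B_M=B(\sqrt M,\sqrt M)$, and these discs
increase to the right half-plane. Subtracting their least supersolution from
$U_M$ we get the least $u_M\geq0$ with
$\partial\bar\partial u_M\leq1_{\mathbb{C}\setminus B_M}-\pi\sum_{j\leq N}\delta_{a_j}$.
Hence $u_M$ increases with $M$, $D_M=B_M\cup\{u_M>0\}$ and
$|D_M\setminus B_M|=\pi N$. The last relation bounds $m_M$, so all $u_M$ vanish on
a common half-plane. Their limit therefore solves \eqref{obstacle}, and it lies
below any other solution. The integral over $D_M\setminus B_M$ converges because
the area is bounded and the integrand tends to $0$ at infinity. For the integral
over $B_M$ we use polar coordinates and
$\int_{-\pi/2}^{\pi/2}\log(2\cos\theta)d\theta=0$.
\end{proof}
\end{lemma}

The next lemma identifies $D$ in the regime of \cite{GHW19,SW}. It is not needed
for the proofs.

\begin{lemma}
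\label{lem:planar}
Let $x(v)=v-\sum_i\varrho_i/(v+\varepsilon_i)$ with $\varepsilon_i,\varrho_i>0$.
Assume that the distinct modes are $x(\varepsilon_i)$, with multiplicities
$\varrho_ix'(\varepsilon_i)$. Then $D=x(\{\Re v>0\})$ and $m=a_1-x(0)$.
\begin{proof}
On the imaginary axis $\Re x$ is negative and increases with $|v|$, and $\Im x$
has the sign of $\Im v$. So $x$ maps the right half-plane conformally onto a
domain $D'\supset\{\Re z\geq0\}$. The function $S(x(v))=x(-v)$ equals $\bar z$ on
$\partial D'$ and has simple poles at the modes, with the multiplicities as
residues. Define $U$ by $\partial U=\bar z-S$ on $D'$ and $U=0$ elsewhere, and put
$u'=U-2(\Re z)_+^2$. Then $u'$ satisfies \eqref{obstacle}, with equality on $D'$.
From $x(v)+x(-v)=-2\sum_i\varrho_i\varepsilon_i/(\varepsilon_i^2-v^2)$ we see that
in $D'$ the function $u'$ decreases strictly with $|\Im z|$ and tends to $0$ at
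infinity. Hence $u'>0$ on $D'$ and $u'\geq u$. The maximum principle on $D'$ gives
$u'\leq u$. The leftmost point of $\overline{D}$ is $x(0)$, and it is $a_1-m$ by
Lemma~\ref{lem:geometry}(b).
\end{proof}
\end{lemma}

\section{Translation into a problem about partitions}
\label{sec:partitions}

Consider $n=2p$ modes $a_1\leq...\leq a_n$. Let $\Sigma$ run through the unitary
conjugates of $\Sigma_0=\diag(1_p,-1_p)$, with invariant measure $d\Sigma$. We
study the probability measure proportional to
\begin{align}
\exp\big(\tfrac12\Tr(A\Sigma)^2\big)\,d\Sigma\;,\qquad A=\diag(a_j-y)\;.
\label{sigma}
\end{align}
Because of $\Sigma^2=1$ the weight is a constant times
$\exp(-\frac14\sum_{i,j}(a_i-a_j)^2|\Sigma_{ij}|^2)$. The measure is thus
independent of the real number $y$, which we call the \emph{base point}.

\begin{lemma}
\label{lem:corner}
For the $N+M$ modes of Lemma~\ref{lem:halfplane}, let $X$ be the upper left
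$N\times N$ corner of $\Sigma$. The density of $M^{1/4}X$ converges pointwise to
that of \eqref{model}, and it is dominated by $Ce^{-\Tr\Phi^4/16}$ with $C$
independent of $M$.
\begin{proof}
Under $d\Sigma$ the corner has the Jacobi density $\det(1-X^2)^{(M-N)/2}$ on
$-1<X<1$. Up to a constant, the logarithm of its density under \eqref{sigma} is
therefore
\[
\frac{M-N}{2}\Tr\log(1-X^2)+\frac12\sum_{i\leq N}(\sqrt M-a_i)^2(X^2)_{ii}
-\frac14\sum_{i,j\leq N}(a_i-a_j)^2|X_{ij}|^2\;.
\]
For $X=M^{-1/4}\Phi$ this tends to $-\sum_ia_i(\Phi^2)_{ii}-\frac14\Tr\Phi^4$.
The domination follows from $\log(1-t)\leq-t-t^2/2$.
\end{proof}
\end{lemma}

It remains to estimate \eqref{sigma} uniformly in the modes. In the statements
about $\Sigma$ below, $U,D,m$ refer to all $n$ modes.

We write partitions in shifted coordinates, as sets
$\hh=\{h_1<...<h_n\}\subset\mathbb{Z}_{\geq0}$. Let
$\chi_\hh(G)=\det(\gamma_i^{h_j})/\det(\gamma_i^{j-1})$ be the character of a
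matrix $G$ with eigenvalues $\gamma_i$. Put
\[
w_h=\frac{1}{2^{\lfloor h/2\rfloor}\lfloor h/2\rfloor!}\;,\qquad
\mathsf{c}(h,h')=\frac{1}{h'-h}\ \text{ if $h'-h$ is odd},\quad
\mathsf{c}(h,h')=0\ \text{ otherwise},
\]
and
\begin{align}
\PP_y(\hh)=\frac{1}{\mathcal{Z}_y}\,\Pf\big(\mathsf{c}(h_i,h_j)\big)\,
\chi_\hh(A)\prod_{h\in\hh}w_h\;,
\label{Py}
\end{align}
normalised to total mass $1$. Let $\hh^e,\hh^o$ be the even and odd elements of
$\hh$, and $\Delta(\hh)$ the Vandermonde product. The Pfaffian vanishes unless
both sets have $p$ elements. In that case it equals
$\Delta(\hh^e)^2\Delta(\hh^o)^2/\Delta(\hh)>0$ by Cauchy's determinant formula. So
$\PP_y$ is a probability measure for $y\leq a_1$, and a finite signed measure in
general. We write $\E_y$ for its integral.

For $y<a_1$ and $r\geq1$ we also need sets $\hh$ which contain $-r$ and no other
negative number. Formula \eqref{Py}, with $w_{-r}=1$ and the same
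$\mathcal{Z}_y$, defines a positive measure $\nu_r$ on these sets. Sums over
$h\in\hh$ never include the negative element.

\begin{proposition}
\label{prop:characters}
\begin{itemize}
\item[(a)] Let $\mathsf{e}_h$ be independent exponential variables of mean $1$.
The law of $|\Sigma_{jj}|$ is the mixture, with weights $\PP_{a_j}(\hh)$, of the
laws of $\exp(-\sum_{h\in\hh^o}\mathsf{e}_h/h)$. In particular, for $k\geq0$,
\begin{align}
\E\,|\Sigma_{jj}|^k=\E_{a_j}\prod_{h\in\hh^o}\frac{h}{h+k}\;,\qquad
\E\log|\Sigma_{jj}|=-\E_{a_j}\sum_{h\in\hh^o}\frac1h\;.
\label{beta}
\end{align}
\item[(b)] Let $y<a_1$ and $2\leq l\leq p$. Let $X^e,X^o$ be the sums of
$1/(h+1)$ over $\hh^e,\hh^o$. Then
\[
\E\Tr(A^{-1}\Sigma)^{2l}\leq C_l\int\big(e^{-2lX^e}+e^{-2lX^o}\big)\,
d\Big(\PP_y+\sum_{r=1}^{2l}\nu_r\Big)\;.
\]
\end{itemize}
\begin{proof}
Put $G=A\Sigma$. Schur's lemma gives
$\int\chi_\hh(G)d\Sigma=\chi_\hh(A)\chi_\hh(\Sigma_0)/\chi_\hh(1)$, also if some
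$h_i$ are negative and $A$ is invertible. At $\Sigma_0$ the rows of the
confluent alternant are $h^i$ and $(-1)^hh^i$ with $i<p$. Hence
\begin{align}
\frac{\chi_\hh(\Sigma_0)}{\chi_\hh(1)}=\mathrm{const}\cdot\sgn(\hh)\,
\frac{\Delta(\hh^e)\Delta(\hh^o)}{\Delta(\hh)}
\label{char0}
\end{align}
if $\hh^e$ has $p$ elements, and $\chi_\hh(\Sigma_0)=0$ otherwise. Here
$\sgn(\hh)$ is the sign of the shuffle which separates the two parities.

The coefficient of $\chi_\hh$ in $e^{\Tr G^2/2}$ is the determinant whose columns
are the coefficients of $\gamma^{h_1},...,\gamma^{h_n}$ in the functions
$\gamma^je^{\gamma^2/2}$, $0\leq j<n$. It splits into an even and an odd block.
With $\eta=\lfloor h/2\rfloor$ each block has the entries
\[
\frac{2^{i-\eta}}{\Gamma(\eta-i+1)}=2^iw_h\,\eta(\eta-1)\cdots(\eta-i+1)\;,
\qquad 0\leq i<p\;.
\]
The coefficient is therefore
$\mathrm{const}\cdot\sgn(\hh)\Delta(\hh^e)\Delta(\hh^o)\prod w_h$. Together with
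\eqref{char0} this shows that $\PP_y(\hh)$ is the relative contribution of
$\chi_\hh$ to the total mass of \eqref{sigma}.

Multiplication by $\Tr G^{-2l}$ produces the sum of the determinants in which one
column index $j$ is lowered by $2l$.

(a) By continuity we may assume that the modes are distinct. For $k=2l$ we have
$\Sigma_{jj}^k=\lim_{y\to a_j}(a_j-y)^k\Tr G^{-k}$. Only characters with $h_1=-k$
survive in this limit, and they arise only from lowering the column of index $0$.
The coefficient of $\{-k\}\cup\hh'$ is then the former coefficient of
$\{0\}\cup\hh'$, and $(a_j-y)^k\chi_{\{-k\}\cup\hh'}(A)$ tends to
$\chi_{\{0\}\cup\hh'}(A)$. Replacing $0$ by $-k$ multiplies \eqref{char0} by
$\prod_{h\in\hh^o}h/(h+k)$. Since $\PP_{a_j}$ is carried by sets containing $0$,
the first formula in \eqref{beta} holds for even $k$. These moments determine a
finite signed measure on $[0,1]$, and $\E\,e^{-k\mathsf{e}_h/h}=h/(h+k)$.

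(b) In one block, column $i$ is replaced by column $i-l$. The result vanishes
unless $i<l$. Treat $\eta_1,...,\eta_p$ as generic complex numbers and put
$Q(\eta)=\prod_j(\eta-\eta_j)$. By Cramer's rule the block is multiplied by
$2^{-l}$ times the coefficient of $\eta(\eta-1)\cdots(\eta-i+1)$ in the polynomial
of degree $<p$ which interpolates $1/((\eta+1)\cdots(\eta+l-i))$ at the $\eta_j$.
This polynomial is
\[
q_i(\eta)=\frac{1}{(\eta+1)\cdots(\eta+l-i)}
+\sum_{r=1}^{l-i}\frac{(-1)^r}{(r-1)!\,(l-i-r)!}\,
\frac{Q(\eta)}{(\eta+r)Q(-r)}\;,
\]
and the coefficient is $\sum_{t\leq i}(-1)^{i-t}q_i(t)/(t!(i-t)!)$. We sum over
$i<l$. The first term of $q_i$ gives
$\sum_{d<l}(-1)^d/(d!(l-1-d)!)=0$, because $l\geq2$. In the second term the sum
over $i$ vanishes unless $t+r=l$. What remains is
\[
\frac1l\sum_{t=0}^{l-1}\frac{(-1)^{l-t}}{t!\,(l-t-1)!}
\prod_{j=1}^p\frac{\eta_j-t}{\eta_j-t+l}\;.
\]
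After multiplication by $\prod_j1/\Gamma(\eta_j+1)$ every summand is entire in the
$\eta_j$, so we can specialise to integers. The only negative value with non-zero
weight is $\eta=t-l$. Thus $\E\Tr G^{-2l}$ is a combination, with coefficients
depending only on $l$, of $2l$ sums of the form \eqref{Py}. In the $j$th of them,
$0\leq j<2l$, the weight $w_h$ is multiplied by $(h-j)/(h-j+2l)$ for
$h\equiv j \bmod 2$, and the site $j-2l$ is admitted with a bounded weight. The
assertion follows from
$|(h-j)/(h-j+2l)|\leq\exp(-2l/(h+1)+C_l/(h+1)^2)$ for $h\geq0$.
\end{proof}
\end{proposition}

\begin{example}
For $n=2$ and modes $0,a$, the entry $\Sigma_{11}$ has a density proportional to
$e^{a^2t^2/2}$ on $[-1,1]$. At base point $0$ we have $\hh=\{0,h\}$ with $h$ odd
and weight proportional to $w_ha^{h-1}/h$. Given $h$, the variable
$e^{-\mathsf{e}_h/h}$ has density $ht^{h-1}$. Indeed
$\sum_{h\text{ odd}}w_h(at)^{h-1}=e^{a^2t^2/2}$.
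\end{example}

We now express \eqref{Py} in Fock space. Move the base point to $0$. Let $V$ be
the real span of the functions $z^ie^{az}$, where $a$ is a mode and $i$ is smaller
than its multiplicity. This space is invariant under $T=\partial_z$, and its
orthogonal complement consists of the functions which vanish at the modes. With
$\hat f(\xi)=\pi^{-1/2}\int\psi_f(s)e^{\mathrm{i}\xi s}ds$ we define, for
functions with real coefficients,
\[
\Omega(f,g)=\Im\int_0^\infty\overline{\hat f}\,\hat g\,d\xi\;,\qquad
\kappa(f,g)=\Re\int_0^\infty\xi\,\overline{\hat f}\,\hat g\,d\xi\;,\qquad
\ell(f)=\hat f(0)\;.
\]
We extend these by linearity where needed. Then
$\Omega(e^{az},e^{a'z})=e^{aa'}\int_0^{a'-a}e^{t^2/2}dt$. The operator
$a'\partial_{a'}-a\partial_a$ maps this function to $(a+a')e^{(a^2+a'^2)/2}$, and
comparison of coefficients gives
\begin{align}
\Omega(f,g)=\sum_{h,h'\geq0}w_hw_{h'}\,\mathsf{c}(h,h')\,f^{(h)}(0)\,g^{(h')}(0)\;.
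\label{Omega}
\end{align}
On $\hat f$ the operator $T$ acts as $-\mathrm{i}\partial_\xi-\mathrm{i}\xi/2$.
Integration by parts yields
\begin{align}
\Omega(Tf,g)-\Omega(f,Tg)=\kappa(f,g)-\ell(f)\ell(g)\;.
\label{lyapunov}
\end{align}
A change of the base point by $t$ translates $\psi_f$. It preserves
$\Omega,\kappa,\ell$ and changes $\|\cdot\|_\sigma$ by a factor of at most
$C\langle t\rangle^{|\sigma|}$.

By the minor summation formula, $\mathcal{Z}_y$ is a non-zero multiple of
$\Pf(\Omega|_V)$. If we change the weights $w_h$ in \eqref{Py} but keep
$\mathcal{Z}_y$, the total mass becomes $\Pf(\Omega'|_V)/\Pf(\Omega|_V)$, where
$\Omega'$ is \eqref{Omega} with the new weights. Define $J:V^*\to V$ by
$\Omega(J\varphi,\cdot)=\varphi$, and let $\Pi e=J\,\Omega(e,\cdot)$ be the
$\Omega$-orthogonal projection onto $V$. By \cite[Thm~1.1]{Rains}, for a finite
set $S$,
\begin{align}
\PP_y(S\subset\hh)=\Pf\begin{pmatrix}
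\delta_h(J\delta_{h'})&\delta_h(\Pi e_{h'})\\
-\delta_{h'}(\Pi e_h)&-\Omega(e_h,(1-\Pi)e_{h'})
\end{pmatrix}_{h,h'\in S}\;.
\label{rains}
\end{align}
By inclusion and exclusion, $\PP_y(S\cap\hh=\emptyset)$ is given by the same
formula with the signs of the diagonal blocks reversed and $1-\Pi$ in place of
$\Pi$ in the off-diagonal blocks.

The site $-r$ comes with the functionals $\delta_{-r}(f)=(T^{-r}f)(0)$ and
$\Lambda_r(f)=\sum_h\mathsf{c}(-r,h)w_hf^{(h)}(0)$. Give it the weight $t$, apply
\eqref{rains} to $S\cup\{-r\}$ and differentiate at $t=0$. This shows that both
formulae hold for $\nu_r$ if the matrix is bordered by two rows and columns, in
which $\delta_{-r}$ and $\Lambda_r$ take the place of $\delta_h$ and
$\Omega(e_h,\cdot)$.

\section{Bounds on the Pfaffian kernel}
\label{sec:kernel}

The base point is still the origin. We write $P$ for any quantity of the form
$C(1+m+|a_1|)^C$. The first lemma says that $V$ fills the domain $D$.

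\begin{lemma}
\label{lem:inout}
\begin{itemize}
\item[(a)] If $\dist(\zeta,D)\geq\rho\geq10$, then for all $f\in V$
\[
|f|_*(\zeta)^2\leq Ce^{-c\rho^2}\int|f|_*^2\,\langle z-\zeta\rangle^{-2}dA\;.
\]
\item[(b)] If $G$ is entire and vanishes at the modes, then
$|G|_*(\zeta)\leq P\langle\zeta\rangle^2e^{-U(\zeta)/2}\|G\|_{-2}$. Dually, the
distance in $\|\cdot\|_2$ from $k_\zeta$ to $V\otimes\mathbb{C}$ is at most
$P\langle\zeta\rangle^2e^{-U(\zeta)/2}$.
\end{itemize}
Part (a) holds for any finite number of modes, with absolute constants.
\begin{proof}
(a) Let $\vartheta(z)=\log|z|^2$ for $|z|\geq2$ and
$\vartheta(z)=|z|^2/4-1+\log4$ otherwise. As $U=0$ on $B(\zeta,\rho)$, the function
$\varphi=|z|^2-U-\vartheta(z-\zeta)$ is subharmonic. Take a cut-off $\chi$ with
support in $B(\zeta,\rho)$, equal to $1$ on $B(\zeta,\rho/2)$ and with bounded
gradient. Facts~\ref{facts}.(4) gives $v$ with
$\bar\partial v=k_\zeta\bar\partial\chi$ and
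\[
\int|v|^2e^{-|z|^2+U}\langle z-\zeta\rangle^2dA\leq Ce^{-c\rho^2}\;.
\]
Near a mode $v$ is holomorphic, and the singularity of $e^U$ forces it to vanish
with the multiplicity of the mode. So $\chi k_\zeta-v$ is entire and orthogonal to
$V$. It follows that
$\langle k_\zeta,f\rangle=\langle(1-\chi)k_\zeta+v,f\rangle$, and we conclude by
Cauchy--Schwarz.

(b) Let $\|G\|_{-2}=1$, so that $|G|_*\leq C\langle z\rangle^2$. This settles
$\zeta\notin D$. By Lemma~\ref{lem:geometry}(b) the function
$\log|G|_*^2+U-4\log|z-a_1+m+1|$ is subharmonic on $D$. On $\partial D$ it is at
most $\log P$, and the maximum principle applies.
\end{proof}
\end{lemma}

For $\varphi\in V^*$ let $\|\varphi\|^2$ be the sum of the squared norms of
$\varphi$ and $\varphi\circ T$ in the dual of $(V,\|\cdot\|_{-1})$. Note that
$\|\langle e,\cdot\rangle\|\leq C\|e\|_2$.

\begin{proposition}
\label{prop:apriori}
For all $\varphi,\varphi'\in V^*$ and all $e,e'$ one has
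\begin{gather*}
|\varphi'(J\varphi)|\leq P\|\varphi\|\,\|\varphi'\|\;,\qquad
|\varphi(\Pi e)|\leq P\|\varphi\|\,\|e\|_2\;,\\
|\Omega(e,\Pi e')|\leq P\|e\|_2\|e'\|_2\;.
\end{gather*}
\begin{proof}
We first show
\begin{align}
\|f\|_{-1}^2\leq P\,\kappa(f,f)\qquad\text{for }f\in V\;.
\label{poincare}
\end{align}
It suffices to do this at the base point $a_1-m$, where $D\subset\{\Re z>0\}$. Put
$q=\|\langle s\rangle^{-1}\psi_f\|_{L^2}$. By \eqref{bargmann} and Plancherel's
theorem, $\|f\|_{-1}\leq Cq$. The form $\kappa(f,f)$ is a multiple of
$\iint|\psi_f(s)-\psi_f(s')|^2(s-s')^{-2}ds\,ds'$. We compare $\psi_f$ with its
mean against $e^{-(s'+t)^2}ds'$, whose modulus is a multiple of $|f|_*(-t)$. With
Lemma~\ref{lem:inout}(a) we get for $t\geq10$
\[
q\leq Ct\,\kappa(f,f)^{1/2}+C|f|_*(-t)\leq Ct\,\kappa(f,f)^{1/2}+Cte^{-ct^2}q\;.
\]
A large fixed $t$ gives \eqref{poincare}.

Let $g=J\varphi$ and suppose that $\ell(g)=0$. Then \eqref{lyapunov} gives
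\[
\kappa(g,g)=-2\Omega(g,Tg)=-2\varphi(Tg)\leq2\|\varphi\|\,\|g\|_{-1}\;,
\]
hence $\|g\|_{-1}\leq P\|\varphi\|$. This is the first bound for $\varphi$ in a
subspace of codimension at most one. Now the form $\varphi'(J\varphi)$ is skew.
Decompose both arguments orthogonally with respect to this subspace. The term in
which both components are normal to it vanishes, and the other terms have just
been estimated. So the first bound holds in general.

The two lowest modes give two elements of $V$, namely $e^{a_1z}$ and the divided
difference of $e^{az-a^2/2}$ at $a=a_1,a_2$. In their span there is $v$ with
$\ell(e-v)=\ell(T(e-v))=0$, and $\|v\|_2\leq P\|e\|_2$ because $a_2-a_1\leq\Gamma$.
Then $\hat e-\hat v$ vanishes to second order at $0$, so that multiplication by
$\sgn\xi$ preserves the $L^2$-norms of its second derivative and of its product
with $\xi^2$. Therefore $\Omega(e-v,\cdot)=\langle\tilde e,\cdot\rangle$ with
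$\|\tilde e\|_2\leq P\|e\|_2$. The other two bounds follow from
$\Pi e=v+J\langle\tilde e,\cdot\rangle$ and
$\Omega(e,\Pi e')=\Omega(v,e')+\langle\tilde e,\Pi e'\rangle$.
\end{proof}
\end{proposition}

We will apply this to two further kinds of functionals. Call $\Lambda$
\emph{tame of size $B$} if $\Lambda(f)=\sum_hb_hw_hf^{(h)}(0)$, where $h$ runs
through one parity class and $|b_h-b_\infty/(h+1)|\leq B/(h+1)^2$ with
$|b_\infty|\leq B$. By \eqref{Omega} and $w_h\sqrt{h!}\leq C(h+1)^{1/4}$,
\begin{align}
\Lambda=b_\infty\Omega(e_i,\cdot)+\langle e,\cdot\rangle
\quad\text{with}\quad i\in\{0,1\}\;,\quad\|e\|_2\leq CB\;.
\label{tame}
\end{align}
In particular $\Lambda_r$ is tame.

The measures $\nu_r$ will only be used at the base point $b=a_1-m-\rho_1$, where
$\rho_1$ is a large absolute constant. There Lemma~\ref{lem:inout}(a) gives
$|\delta_0(g)|^2\leq\frac12\|g\|_{-1}^2$ on $V$. Since
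$\|g\|_{-1}^2\leq|\delta_0(g)|^2+\|Tg\|_{-1}^2$, we obtain
$\|g\|_{-1}^2\leq2\|Tg\|_{-1}^2$ and thus
\begin{align}
\|\delta_{-r}\|\leq C_r\;.
\label{negative}
\end{align}

\begin{corollary}
\label{cor:parity}
Let $Y_k=\sum_{h\in\hh}(-1)^h\log(1+\frac{k}{h+1})$ with $k\geq0$. For a base
point $y\leq a_1$ one has $\E_ye^{\pm Y_k}\leq P(1+k)^C$. At the base point $b$,
the integrals $\int e^{\pm Y_k}d\nu_r$ are bounded in terms of $r,k,m$.
\begin{proof}
The factor $e^{Y_k}$ multiplies $w_h$ by $g(h)=(h+1+k)/(h+1)$ for even $h$ and by
$1/g(h)$ for odd $h$. For even $h$ and odd $h'$,
\[
\frac{g(h)}{g(h')}\,\mathsf{c}(h,h')=\mathsf{c}(h,h')+\frac{k}{(h+1)(h'+1+k)}\;.
\]
So $\Omega'=\Omega+\Lambda\wedge\Lambda'$ with tame functionals of size
$C(1+k)$, and the ratio of Pfaffians is $1\pm\Lambda'(J\Lambda)$. We conclude by
\eqref{tame} and Proposition~\ref{prop:apriori}. The case $e^{-Y_k}$ is the same.
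The site $-r$ adds one more term $\delta_{-r}\wedge\Lambda''$ with tame
$\Lambda''$. The ratio is then a fixed polynomial in the pairings of four
functionals, and we use \eqref{negative}.
\end{proof}
\end{corollary}

\section{The local law}
\label{sec:local}

For a base point $y$ and $H\geq0$ let
\[
\mathcal{N}(H)=\#\big(\hh\cap[0,H]\big)\;,\qquad
\mathcal{A}(H)=\frac1\pi\,\big|D\cap B(y,\sqrt H)\big|\;,\qquad
H_0=\lfloor m^2/200\rfloor\;.
\]

\begin{proposition}
\label{prop:local}
There is an absolute $\delta>0$ such that for $y=a_1$
\begin{align}
\PP_y\big(\{0,...,H_0\}\not\subset\hh\big)&\leq Ce^{-m^2/50}\;,
\label{frozen}\\
\PP_y\big(|\mathcal{N}(H)-\mathcal{A}(H)|>(1+H)^{1-\delta}\big)&\leq Ce^{-3H}
\qquad\text{for all integers }H\geq0\;.
\label{local}
\end{align}
For $y=b$, the bound \eqref{local} holds for $\PP_y$ and for $\nu_r$, with $C$
depending also on $m$ and $r$.
\end{proposition}

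The proof uses a dimension count. We put $y=0$, $R=\sqrt H$, $\rho=R^{1/4}$, and
denote by $p_H$ the orthogonal projection onto the complex span of
$e_0,...,e_H$. For large $R$, call a quantity \emph{negligible} if it is at most
$R^Ce^{-c\rho^2}$. The tail bounds for the Poisson distribution give
\begin{align}
\|p_Hk_\zeta\|_0\leq e^{-c(|\zeta|-R)^2}\ \ (|\zeta|\geq R)\;,\qquad
\|(1-p_H)k_\zeta\|_2\ \text{is negligible}\ \ (|\zeta|\leq R-\rho)\;.
\label{poisson}
\end{align}

\begin{lemma}
\label{lem:rank}
Let $\mathcal{X}$ be a linear map of norm at most $R^C$ from the range of $p_H$ to
a Hilbert space. Suppose that $\mathcal{X}p_Hk_\zeta$ is negligible for all
$\zeta\in B(0,R-\rho)$ outside a set $F$. Let $F'$ be the $2\rho^2$-neighbourhood
of $F$. Then $\mathcal{X}$ differs by a map of negligible norm from a map of rank
at most $\frac1\pi|F'\cap B(0,R)|+CR^{7/4}$.
\begin{proof}
Let $\zeta$ vary in a square of side $\rho^2$. The functions $\psi_{k_\zeta}$ are
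modulated Gaussians. Up to negligible errors they are supported in a common
interval of length $\rho^2+2\rho$, and their Fourier series on it involve only
frequencies from a common interval of length $2(\rho^2+2\rho)$. So all these
$k_\zeta$ lie at negligible distance from a space of dimension at most
$(\rho^2+2\rho)^2/\pi+1$.

Tile the plane by such squares and select those which meet $F\cap B(0,R)$ or the
annulus $\big||\zeta|-R\big|\leq\rho$. Their area is at most
$|F'\cap B(0,R)|+CR^{3/2}$. In
$\mathcal{X}=\frac1\pi\int\mathcal{X}p_Hk_\zeta\,\langle k_\zeta,\cdot\rangle\,dA$
the other squares contribute negligibly, by hypothesis and \eqref{poisson}. On
each selected square we replace the first $k_\zeta$ by its projection onto the
space just found.
\end{proof}
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
For \eqref{frozen} we may assume that $m$ is large. Let $h\leq H_0$, and let $G$
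vanish at the modes. We use Cauchy's estimate on the circle $|z|^2=h+1$, together
with Lemmas~\ref{lem:inout}(b) and \ref{lem:geometry}(b), and get
$|\delta_h(G)|\leq Pe^{-m^2/32}\|G\|_{-2}$. By duality there is $v\in V$ with
$\|e_h-v\|_2\leq Pe^{-m^2/32}$. Now
$\PP_y(h\notin\hh)=\delta_h((1-\Pi)(e_h-v))$, and
Proposition~\ref{prop:apriori} gives \eqref{frozen}. Since $\mathcal{A}(H)=H$ for
$H\leq m^2$, this implies \eqref{local} for $H\leq H_0$.

In all remaining cases we may assume that $H$ is large and $P\leq R^C$. Then all
entries of \eqref{rains} with $h,h'\leq H$ are at most $R^C$.

\emph{Upper bound.} Define a linear map by
\[
\mathcal{X}e_h=\big(\delta_h(J\delta_{h'}),\ \delta_h(\Pi e_{h'})\big)_{h'\leq H}\;.
\]
Up to a negligible error, $\mathcal{X}p_Hk_\zeta$ is obtained for
$|\zeta|\leq R-\rho$ by putting the functional
$f\mapsto f(\bar\zeta)e^{-|\zeta|^2/2}$ in place of $\delta_h$. If
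$\dist(\zeta,D)>\rho$, its norm is negligible by Lemma~\ref{lem:inout}(a) and
Cauchy's estimate for $Tf$; note that $D$ is symmetric about $\mathbb{R}$. So
Lemma~\ref{lem:rank} applies with $F=\{\zeta:\dist(\zeta,D)\leq\rho\}$. We have
$F'\setminus D\subset S_{3\rho^2}$. By Lemma~\ref{lem:geometry}(c), all but
$j_0=\mathcal{A}(H)+CR^{2-\delta_1}$ singular values of $\mathcal{X}$ are
negligible, where $\delta_1=\min(\frac14,\frac{\delta_0}{2})$.

Let $S\subset[0,H]$ have at least $j_0+R^{7/4}$ elements. Half of the rows of the
matrix in \eqref{rains} form a submatrix of $\mathcal{X}$, up to transposition.
The matrix therefore has at least $R^{7/4}$ negligible singular values, and the
others are at most $R^C$. Hence $\PP_y(S\subset\hh)\leq R^{CH}e^{-cR^{9/4}}$. There
are at most $2^{H+1}$ sets $S$, so that
$\PP_y(\mathcal{N}(H)\geq j_0+R^{7/4})\leq e^{-3H}$.

\emph{Lower bound.} We count the empty sites, with
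\[
\mathcal{X}e=\big(\delta_{h'}((1-\Pi)e),\ \Omega(e_{h'},(1-\Pi)e)\big)_{h'\leq H}\;.
\]
This expression vanishes on $V$. By Lemma~\ref{lem:inout}(b),
Proposition~\ref{prop:apriori} and \eqref{poisson}, Lemma~\ref{lem:rank} applies
with $F=\{U\leq\rho^2\}$. By \eqref{harnack}, the points of $F'\cap D$ outside the
strip $|\Im z|\leq C\rho^2$ belong to $S_{C\rho^2}$. So all but
$H-\mathcal{A}(H)+CR^{2-\delta_1}$ singular values are negligible. The same
determinant estimate, applied to $\PP_y(S\cap\hh=\emptyset)$, proves
\eqref{local} for any $\delta<\delta_1/2$.

For $\nu_r$ the matrices have two further rows and columns. Their entries are at
most $R^C$ by \eqref{tame} and \eqref{negative}. The number of negligible singular
values drops by at most two, which does not affect the estimates.
\end{proof}

Let $H^*$ be the largest integer $H$ for which the event in \eqref{local} occurs,
or $0$ if there is none. Then $e^{2H^*}$ has a bounded integral. For a function $g$
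which decreases to $0$, partial summation gives
\begin{align}
\Big|\sum_{h\in\hh}g(h)-\frac1\pi\int_Dg(|z-y|^2)dA\Big|
\leq\int_0^{H^*+1}\!\!(1+t)|g'(t)|dt+C\int_0^\infty\!(1+t)^{1-\delta}|g'(t)|dt\;.
\label{linear}
\end{align}

\section{The lowest mode}
\label{sec:lowest}

In this section $y=a_1$. We first remove the dependence on $m$ from
Corollary~\ref{cor:parity}.

\begin{lemma}
\label{lem:parity}
One has $\E_ye^{\pm Y_k}\leq C(1+k)^C$ for all $k\geq0$. Moreover,
$Y=\sum_{h\in\hh,\,h>H_0}(-1)^h/(h+1)$ tends to $0$ in probability as
$m\to\infty$.
\begin{proof}
By Corollary~\ref{cor:parity} we need only consider large $m$ and, for the first
claim, $k\leq\sqrt m$. Let $Y_k'$ be the part of $Y_k$ with $h\leq H_0$. For
$k\leq2m$ we have $Y_k=Y_k'+kY+O(1)$. If $\{0,...,H_0\}\subset\hh$, then $Y_k'$ is
an alternating sum and $|Y_k'|\leq\log(1+k)$. In any case
$|Y_k'|\leq Cm\log m$. By \eqref{frozen}, $\E_ye^{2|Y_k'|}\leq C(1+k)^2$.

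We take $k=2m$ and get $\E_ye^{\pm mY}\leq m^C$ from
Corollary~\ref{cor:parity} and Cauchy--Schwarz. This proves the second claim. By
Jensen's inequality it also gives $\E_ye^{\pm2kY}\leq C$ for $k\leq\sqrt m$, and
Cauchy--Schwarz yields the first claim.
\end{proof}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:moments}]
Let $g(t)=\log(1+\frac k{1+t})$. By monotonicity,
\[
\log\prod_{h\in\hh^o}\frac h{h+k}
=-\frac12\sum_{h\in\hh}g(h)+\frac12Y_k+O(\log(1+k))\;.
\]
Since $(1+t)|g'(t)|=k/(1+t+k)$, the right-hand side of \eqref{linear} is at most
$H^*+Ck^{1-\delta}$. We insert this into \eqref{beta}. Using
Lemma~\ref{lem:parity}, with Cauchy--Schwarz for the upper bound and Jensen's
inequality for the lower bound, we obtain
\begin{align}
\log\E\,|\Sigma_{11}|^k=-\frac1{2\pi}\int_D
\log\Big(1+\frac k{1+|z-a_1|^2}\Big)dA+O(k^{1-\delta})\;.
\label{sigma-moments}
\end{align}
Lemmas~\ref{lem:halfplane} and \ref{lem:corner} allow us to let $M\to\infty$.
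\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dichotomy}(a)]
By Lemmas~\ref{lem:halfplane} and \ref{lem:corner} it suffices to treat
$\Sigma_{11}$ along a sequence with $m\to\infty$. In
Proposition~\ref{prop:characters}(a) we write
\[
\sum_{h\in\hh^o}\frac{\mathsf{e}_h}{h}
=\sum_{h\in\hh^o}\frac{\mathsf{e}_h-1}{h}+\sum_{h\in\hh^o}\frac1h\;.
\]
With probability tending to one, $\hh$ contains $0,...,H_0$ and no event in
\eqref{local} occurs. Then $\sum_{h\in\hh,\,h>H_0}1/h$ is deterministic up to
$O(H_0^{-\delta})$. Together with $Y\to0$ this shows that the second sum, minus a
deterministic number, tends to $0$ in probability. The first sum converges in law
to $\sum_{h\text{ odd}}(\mathsf{e}_h-1)/h$. The Laplace transform of the latter is
\[
\prod_{h\text{ odd}}\frac{h\,e^{k/h}}{h+k}
=c^k\,\frac{\Gamma(\frac{1+k}2)}{\Gamma(\frac12)}\;,
\]
which is the $k$th absolute moment of a centred Gaussian. As $\Sigma_{11}$ is
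symmetric, it converges after rescaling to a non-degenerate Gaussian. By
\eqref{sigma-moments} we have $\E\,\Sigma_{11}^4\leq C(\E\,\Sigma_{11}^2)^2$, so
that we may rescale by the standard deviation.
\end{proof}

We compare Theorem~\ref{thm:moments} for $k$ and for $2$. With $t=1+|z-a_1|^2$,
the function $\frac k2\log(1+\frac2t)-\log(1+\frac kt)$ equals
$\frac kt+O(\frac k{t^2}+\log(1+\frac kt))$ for $t\leq k+1$, and it is
$O(k^2/t^2)$ for larger $t$. Therefore
\begin{align}
\log\E\,|\phi_{11}|^k=\frac k{2\pi}\int_{D\cap B(a_1,\sqrt k)}
\frac{dA}{1+|z-a_1|^2}+O(k)\;.
\label{growth}
\end{align}
Because $D\subset\{\Re z>a_1-m\}$, this is at most $\frac k4\log k+C(1+m)k$. This
proves the first bound in Theorem~\ref{thm:dichotomy}(b).

\section{The other matrix entries}

We prove the remaining two bounds in Theorem~\ref{thm:dichotomy}(b). Constants may
now depend on $m_0$. Put
\[
L(y)=\frac1{2\pi}\int_D\frac{dA}{1+|z-y|^2}\;.
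\]
The gradient of the integrand is integrable over $\mathbb{C}$, so
$|L(y)-L(y')|\leq C|y-y'|$. By \eqref{sigma-moments},
$\E\,\Sigma_{11}^2\asymp e^{-2L(b)}$. At the base point $b$, \eqref{linear} gives
\begin{align}
|X^e+X^o-2L(b)|\leq\log(2+H^*)+C\;.
\label{X}
\end{align}

\begin{lemma}
\label{lem:trace}
At the base point $b$ one has $\E\Tr(A^{-1}\Sigma)^{2l}\leq C_le^{-2lL(b)}$ for
$2\leq l\leq p$.
\begin{proof}
We have $2l(X^e-X^o)=Y_{2l}+O(l^2)$. By \eqref{X}, the integrand in
Proposition~\ref{prop:characters}(b) is at most
$C_le^{-2lL(b)}(2+H^*)^le^{|Y_{2l}|/2}$. We conclude by Cauchy--Schwarz,
Proposition~\ref{prop:local} and Corollary~\ref{cor:parity}.
\end{proof}
\end{lemma}

For $a_j>a_1$ the measure $\PP_{a_j}$ is signed, so that the local law does not
apply to it. We use analyticity in the base point instead.

\begin{lemma}
\label{lem:log}
One has $|\E\log|\Sigma_{jj}|+L(b)|\leq C'$, where $C'$ depends also on an upper
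bound for $a_j-a_1$.
\begin{proof}
Let $g(h)=1/h$ for $h\geq1$ and $g(0)=0$. Multiply $w_h$ by $1+t(-1)^hg(h)$. To
first order in $t$, the kernel $\mathsf{c}(h,h')$ with $h$ even and $h'$ odd
changes by $t/(hh')$ if $h>0$, and by $-t/h'^2$ if $h=0$. The variation of
$\Omega$ thus consists of two wedge products of tame functionals. By
Proposition~\ref{prop:apriori}, $\E_{a_j}\sum_{h\in\hh}(-1)^hg(h)$ is bounded. In
view of \eqref{beta} and \eqref{X} it remains to show that
\begin{align}
\E_{a_j}\sum_{h\in\hh}g(h)-\E_b\sum_{h\in\hh}g(h)\quad\text{is bounded}.
\label{todo}
\end{align}
We use $1/h=\int_0^1q^{h-1}dq$. The range $q\leq\frac12$ contributes a bounded
amount, because $\PP_y(h\in\hh)=\delta_h(\Pi e_h)=O((1+h)^2)$ at both base points.

Let $q=1-\epsilon\geq\frac12$, take $b$ as the origin and put
$F(y)=\E_y\sum_{h\in\hh}q^h$. Then $F(y)=\Tr(\Pi Q_y)$, where
$(Q_yf)(z)=e^{\epsilon yz-\epsilon y^2}f(qz+\epsilon y)$ is the translate of the
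operator $e_h\mapsto q^he_h$. The matrix elements $Q_{hh'}$ of $Q_y$ have the
generating function $\exp(qzz'+\epsilon y(z+z')-\epsilon y^2)$. A Gaussian
integration gives, for complex $y$,
\[
\sum_{h,h'}q^{-(h+h')/2}|Q_{hh'}|^2\leq C\epsilon^{-2}e^{C\epsilon|y|^2}\;.
\]
As $|\delta_h(\Pi e_{h'})|\leq C(1+h)(1+h')$, the function $F$ is entire, and
$|F(y)|\leq C\epsilon^{-C}$ for $|y|\leq2\epsilon^{-1/2}$. On the other hand
$0\leq F(y)\leq1/\epsilon$ for real $y\leq0$, since $\PP_y$ is then a probability
measure.

The Taylor polynomial of $F$ of degree $d=\lceil C\log(2/\epsilon)\rceil$ differs
from $F$ by at most $1$ on $|y|\leq\epsilon^{-1/2}$. By Markov's inequality its
derivative is at most $Cd^2\epsilon^{-1/2}$ on $[-\epsilon^{-1/2},0]$. By
Chebyshev's inequality for polynomials, this bound grows on $[0,a_j]$ by a factor
of at most $\exp(Cd\,a_j^{1/2}\epsilon^{1/4})\leq C'$. Hence
$|F(a_j)-F(0)|\leq C'\epsilon^{-1/2}\log^2(2/\epsilon)$ for small $\epsilon$. For
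the other $\epsilon$ the difference is bounded. Integration over $\epsilon$ gives
\eqref{todo}.
\end{proof}
\end{lemma}

\begin{proof}[End of the proof of Theorem~\ref{thm:dichotomy}(b)]
The trace in Lemma~\ref{lem:trace} is the $2l$th power of a Schatten norm of
$A^{-1/2}\Sigma A^{-1/2}$. It does not increase when we pass to the
$N\times N$ corner, and $\mathsf{R}\leq CA^{-1}$ there. We divide by the
appropriate power of $\E\,\Sigma_{11}^2\asymp e^{-2L(b)}$ in
Lemmas~\ref{lem:trace} and \ref{lem:log}, and let $M\to\infty$ by
Lemma~\ref{lem:corner}. The constants are uniform because $m_M\leq m$.
\end{proof}

\section{Zero sets}
\label{sec:zeros}

Let $U^N,D^N,m^N$ be the data of Lemma~\ref{lem:geometry} for the modes
$a_1,...,a_N$ alone. Every solution of \eqref{obstacle} is a supersolution, so
$m\geq m^N$ for every shift $\mu_N$. If $\mu_N$ is so negative that the shifted
$\overline{D^N}$ lies in the left half-plane, then $u$ is the shifted $U^N$ and
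$m=m^N$.

\begin{lemma}
\label{lem:zeros}
The sequence $m^N$ is non-decreasing. It is bounded if and only if condition (iii)
of Theorem~\ref{thm:criterion} holds. In this case the functions in Fock space
which vanish at all modes form a space of infinite dimension.
\begin{proof}
Clearly $U^N$ increases with $N$. If $m^N$ is bounded, then all $D^N$ lie in a
common half-plane. Let $\zeta\to-\infty$. By Lemma~\ref{lem:inout}(a), the
orthogonal projection of $k_\zeta$ onto the closed span of all spaces $V$ tends to
$0$. The unit vectors $k_\zeta$ tend weakly to $0$, so the orthogonal complement
of this span has infinite dimension.

Conversely, let $G$ vanish at all modes and have norm $1$. Then $-\log|G|_*^2$ is
a supersolution for every $N$. Fix $z_0$ with $G(z_0)\neq0$. By
Lemma~\ref{lem:geometry}(b), either $m^N\leq4|z_0-a_1|$ or
$(m^N)^2\leq-16\log|G|_*^2(z_0)$.
\end{proof}
\end{lemma}

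\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Suppose that (iii) fails. Then $m\to\infty$ for every choice of $\mu_N$. By
Theorem~\ref{thm:dichotomy}(a), any limit in law of multiples of $\Phi_{11}$ is
Gaussian. So (i) implies (iii).

If (iii) holds, there are $\mu_N$ for which $m$ is bounded. Take any such
sequence and $Z_N=\E\,\Phi_{11}^2$. By Theorem~\ref{thm:dichotomy}(b) every entry
of $\phi$ has bounded moments of all orders. A subsequence therefore converges in
law, together with all moments. The negative part of $\log|\phi_{jj}|$ has bounded
expectation, so the limit has no atom at $\phi_{jj}=0$. In the limit $\phi_{11}$
has variance $1$ and $\E\,|\phi_{11}|^k\leq(Ck)^{k/4}$, which excludes a Gaussian
law. This is (ii), and (ii) implies (i).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:weyl}]
The number of modes $a_j=E_j/\sqrt\lambda$ below $t$ is
$(\beta\lambda/2+o(1))t^2$.

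Suppose that $m$ is bounded along a subsequence. Take $a_1-m$ as the origin and
consider $U_M,D_M$. By Lemma~\ref{lem:geometry}(a,b), $D_M$ meets the circle
$|z|=r$ in an arc $|\arg z|<\theta(r)\leq\frac\pi2$. The mean of $U_M$ over this
circle is at most $r^2$, because $U_M(0)=0$ and $\partial\bar\partial U_M\leq1$. We
test $\partial\bar\partial U_M=1_{D_M}-\pi\sum_j\delta_{a_j}$ against the harmonic
function $\Re z^{-2}$, cut off smoothly and radially on $1\leq r\leq2$ and
$R\leq r\leq2R$. The left-hand side gives $O(1)$. For $N,M$ large compared with
$R$ we obtain
\begin{align}
\frac1{\log R}\int_1^R\sin2\theta(r)\,\frac{dr}r=\pi\beta\lambda+o(1)
\qquad(R\to\infty)\;.
\label{angle}
\end{align}
The same relation follows for $D$. It is impossible if $\pi\beta\lambda>1$,
including the case $\beta=\infty$. Otherwise, since the sine is concave on
$[0,\pi]$, the corresponding mean of $2\theta$ lies in
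$[\pi\alpha-o(1),\pi(1-\alpha)+o(1)]$. By \eqref{growth},
\[
\log\E\,|\phi_{11}|^k=\frac k{2\pi}\int_1^{\sqrt k}2\theta(r)\,\frac{dr}r+O(k)\;.
\]
For a continuum limit with non-Gaussian $\phi_{11}$,
Theorem~\ref{thm:dichotomy} shows that $m$ is bounded, that
$Z_N\asymp\E\,\Phi_{11}^2$ and that the moments converge. This proves the asserted
bounds on the moments.

Finally let $\pi\beta\lambda<\tau<1$. The function $U_0=(\Re z-|\Im z|)_+^2$
satisfies $\partial\bar\partial U_0\leq1-\sigma$, where $\sigma$ is the measure
$t\,dt$ on the positive axis. Put $t_i=(1+\epsilon)^i$. Let $\sigma_i$ and
$\sigma_i'$ be the restrictions of $\sigma$ and of $\pi\sum_j\delta_{a_j}$ to
$[t_i,t_{i+1})$. For $i\geq i_0(\epsilon)$ the mass of $\sigma_i'$ is at most
$\tau$ times that of $\sigma_i$.

Fix $K$ so large that the Poisson kernels of the disc $B(t_i,K\epsilon t_i)$ at
any two points of $[t_i,t_{i+1})$ have ratio at least $\tau$. Let $v_i$ be the
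Green potential of $\sigma_i'-\sigma_i$ in this disc, extended by zero. By the
choice of $K$, the part of $\partial\bar\partial v_i$ on the boundary circle is
non-positive, so that $\partial\bar\partial v_i\leq\sigma_i-\sigma_i'$. Moreover
$v_i\geq-C_K\epsilon t_i^2$. For small $\epsilon$ every point lies in $O(K)$ of the
discs, and $U_0\geq t_i^2/4$ on the $i$th disc. Hence
$U_0+\sum_{i_0\leq i\leq i_1}v_i$ is non-negative. It is a supersolution for the
modes in $[t_{i_0},t_{i_1+1})$ which vanishes on the left half-plane, for every
$i_1$. By Lemma~\ref{lem:zeros}, a space of infinite dimension vanishes at all
modes beyond $t_{i_0}$. It contains a non-zero function which also vanishes at the
finitely many other modes.
\end{proof}

\section{Outlook}
\label{sec:outlook}

The involution of \cite{HW,HSW} organises the formal expansion of the quartic
Kontsevich model. We have shown that the domain of which it gives the Schwarz
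function also controls the measure, and that it decides for every spectrum whether
the lowest mode remains interacting.

Several points are not settled here. We do not prove that the continuum limit is
unique for given $m$, nor that its entries between different eigenspaces of $E$ are
non-zero. For $m\to\infty$ we expect that every finite corner of $\phi$ converges
to the Gaussian unitary ensemble, but our proof covers $\phi_{11}$ only. The last
two questions seem to require a version of Proposition~\ref{prop:characters} with
several base points.

In dimension four, \eqref{angle} has the two constant solutions
$2\theta=\pi(1-\alpha)$ and $2\theta=\pi\alpha$. We expect that both occur, the
first for the mass renormalisation of \cite{GHW20} and the second in a massless
phase at very negative $\mu_N$. By Theorem~\ref{thm:moments} this is now a question
about the obstacle problem \eqref{obstacle} alone.

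\end{document}
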